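\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide,url}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\abs}[1]{\left|{#1}\right|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Values of traces of Frobenius]{On the values of traces of Frobenius: power lower bounds without the Riemann hypothesis}
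\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
We prove unconditionally that the traces of Frobenius at the primes $p\le x$ in a finitely ramified $\ell$-adic
representation either lie in a fixed finite set or take at least $x^c$ distinct values.
In particular, the difference of the numbers of points modulo $p$ of two schemes of finite type over $\Z$
is either bounded or infinitely often larger than a fixed power of $p$ in absolute value.
If the trace is nowhere locally constant on the image of the representation, then any $c<1/(d+1)$ is admissible,
where $d$ is the dimension of the image, and the sum of $\log p/p$ over the primes $p\le x$ with a given trace
is at most $(1+o(1))\log\log x$, whatever the value of $d$.
The results apply to abelian varieties of any dimension and to modular forms.
\end{abstract}

\maketitle
\tableofcontents

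\section{Introduction}
In this paper we consider the traces of Frobenius $a_p$ in an $\ell$-adic Galois representation, and ask how many
distinct values they take for $p\le x$ and how large these values are.
For representations of geometric origin, the heuristics of Lang and Trotter \cite{LT} predict that
there are at least $x^c$ values for some $c>0$, unless there are only finitely many.
The basic result is due to Serre \cite[Th\'eor\`eme 10]{Se81}. Suppose that the image of the representation has dimension $d$
and that the trace is nowhere locally constant on it. Then the proportion of the primes $p\le x$ with a given trace is
$\ll x^{-1/(2d)+\epsilon}$ under the Riemann hypothesis for Dedekind zeta functions (GRH), and
$\ll(\log x)^{-1/d+\epsilon}$ unconditionally.

The exponents have since been improved in important cases, but the gap between a power of $x$ and a power of $\log x$ has remained.
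For instance, for a generic abelian variety of arbitrary dimension it is known that $\abs{a_p}$ usually exceeds a power of $p$
under GRH, and a power of $\log p$ without it \cite{CDSS,CW}.
For modular forms without complex multiplication the size of $a_p$ is well understood, but the unconditional bound of Thorner and Zaman \cite{TZ}
for the frequency of a given value saves only a factor $(\log x)/(\log\log x)^2$.
(The supersingular primes of an elliptic curve are a well-known exception \cite{El}.)
The difficulty is that the effective Chebotarev theorem \cite{LO} needs $\log x$ to exceed the degree of the field, so that
one can only work modulo a power of $\log x$.
The Riemann hypothesis for totally real and CM fields, announced in \cite{Liu}, does not apply here,
since complex conjugation is in general not central in the Galois groups which occur.

Our purpose is to prove the power lower bound for every $\ell$-adic representation, with no assumption on zeros of $L$-functions or on automorphy.
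We describe the main estimates in the situation above, and refer to \S\ref{sec: ladic} for the general statements.
Uniformly over all finite non-empty sets $A$ we have
\begin{equation} \label{eq: intro1}
\sum_{p\le x,\ a_p\in A}\frac{\log p}p\le(d+1)\log\abs{A}+o(\log x).
\end{equation}
Consequently,
\begin{equation} \label{eq: intro2}
\#\{a_p:p\le x\}\ge x^{\frac1{d+1}-o(1)}.
\end{equation}
For a single value $t$ we obtain
\begin{equation} \label{eq: intro3}
\sum_{p\le x,\ a_p=t}\frac{\log p}p\le\log\log x+O(\log\log\log x).
\end{equation}
For comparison, Serre's unconditional theorem bounds the last sum by $(\log x)^{1-1/d+\epsilon}$, and for modular forms \cite{TZ}
gives $O((\log\log x)^3)$. The exponent $1/(d+1)$ in \eqref{eq: intro2} equals the saving obtained under GRH by Cojocaru and Wang \cite{CW}
for a non-zero trace of a generic abelian variety.

The method is taken from the recent proof by OpenAI that Landau--Siegel zeros do not exist \cite{OAI} (see also \cite{Ba1,Ke}).
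There, the Frobenius congruence is used to show that an interpolation determinant in a biquadratic field is highly divisible,
and this is compared with its archimedean size. Comparisons of this kind go back to Dobrowolski \cite{Do} and Cantor--Straus \cite{CS}.
Banks \cite{Ba2} extended the exclusion of Landau--Siegel zeros to a general base field, using a zero estimate of Masser.
In \S\ref{sec: finite} we adapt the determinant argument to Galois extensions of arbitrary degree, with a direct proof of the required zero estimate.
In \S\ref{sec: ladic} we apply the resulting inequality in an $\ell$-adic tower. There the root discriminant grows only like the modulus,
so that we can work modulo a power of $x$, and this gives \eqref{eq: intro1}--\eqref{eq: intro3}.
The remaining sections treat point counts of schemes (\S\ref{sec: schemes}), abelian varieties (\S\ref{sec: av})
and modular forms (\S\ref{sec: mf}).

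We stress that we do not prove the Lang--Trotter conjecture, nor a power saving for the frequency of an individual value.
The lower bound \eqref{eq: intro2} holds for every large $x$, but our upper bounds are averages over the size of $p$,
and the densities that we obtain are logarithmic ones.

\section{An estimate for finite Galois extensions} \label{sec: finite}

\subsection{}
Let $L\subset\C$ be a Galois extension of $\Q$ of degree $n$, with Galois group $\Gamma$, ring of integers $\OO_L$,
discriminant $d_L$ and root discriminant $\rd(L)=\abs{d_L}^{1/n}$.
For a prime $p$ which is unramified in $L$, let $\sigma_p\subset\Gamma$ be its Frobenius conjugacy class.
Throughout the paper, a condition on $\sigma_p$ includes the requirement that $p$ is unramified.

\begin{proposition} \label{prop: finite}
Let $C\subset\Gamma$ be stable under conjugation and let $\delta=\abs{C\cup\{1\}}/n$. Then for all $x\ge n$ we have
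\[
\sum_{n<p\le x,\ \sigma_p\subset C}\frac{\log p}p\le(1+\delta)\log\rd(L)+19\,\delta\log x+29.
\]
\end{proposition}

For the proof we need two lemmas. Let $c\in\Gamma$ be complex conjugation (possibly trivial) and set
\[
L_\R=\{z\in\C^\Gamma:z_{cg}=\overline{z_g}\text{ for all }g\in\Gamma\}.
\]
This is a real vector space of dimension $n$, which contains $\OO_L$ as a lattice through $\theta\mapsto(g\theta)_{g\in\Gamma}$.
The first lemma is a standard property of ideal lattices (cf.~\cite{BF}).

\begin{lemma} \label{lem: cover}
Let $t_g$, $g\in\Gamma$, be positive numbers with $t_{cg}=t_g$ and $\prod_gt_g\ge\abs{d_L}$.
Then for any $z\in L_\R$ there exists $\theta\in\OO_L$ such that
\[
\sum_{g\in\Gamma}t_g^{-2}\abs{g\theta-z_g}^2\le n/4.
\]
\end{lemma}

\begin{proof}
Endow $L_\R$ with the Euclidean inner product $\sum_gt_g^{-2}z_g\overline{w_g}$.
For $\xi\in L$, the inner product of $\theta\in\OO_L$ with the vector $(t_g^2\,\overline{g\xi})_g$ is $\Tr_{L/\Q}(\theta\xi)$.
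Hence the lattice dual to $\OO_L$ consists of these vectors, with $\xi$ in the inverse different of $L$.
For such $\xi\ne0$ we have $\abs{\Nm_{L/\Q}\xi}\ge\abs{d_L}^{-1}$, so the squared length of the vector is
\[
\sum_gt_g^2\abs{g\xi}^2\ge n\Big(\abs{\Nm_{L/\Q}\xi}\prod_gt_g\Big)^{2/n}\ge n.
\]
By Banaszczyk's transference theorem \cite[Theorem 2.2]{Ban}, the product of the covering radius of a Euclidean lattice of rank $n$
and the length of a shortest non-zero vector of its dual is at most $n/2$.
The covering radius of $\OO_L$ is therefore at most $\sqrt n/2$.
\end{proof}

The second lemma is the zero estimate. If $S\subset\Gamma$, $P\in\C[X_g:g\in S]$ and $\theta\in L$, we write $P(\theta)$ for the value of $P$
at the point $(g\theta)_{g\in S}$.

\begin{lemma} \label{lem: zero}
Let $S\subset\Gamma$ be non-empty, let $U\ge1$, and set
\[
K=2\sqrt n\,U^2,\qquad R=\rd(L)\,K^{2\abs{S}/n}.
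\]
For any non-zero $P\in\C[X_g:g\in S]$ of total degree at most $U$ there exists $\theta\in\OO_L$ such that $P(\theta)\ne0$ and
\begin{equation} \label{eq: ball}
\sum_{g\in\Gamma}\abs{g\theta}^2\le nR^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $S'=S\cup cS$ and let $V\subset\C^{S'}$ be the projection of $L_\R$, with the standard Euclidean norm.
Since $V$ is a real form of $\C^{S'}$, the polynomial $P$ does not vanish identically on $V$.
Let $z_0$ be a point where $\abs{P}$ attains its maximum on the closed ball $\mathcal B\subset V$ of radius $R$ about the origin.
We may assume that $P(z_0)=1$.

By the Markov inequality in Kellogg's form \cite{Kel}, if a real polynomial of degree at most $U$ is bounded in absolute value by $1$
on a Euclidean ball of radius $R$, then its gradient has length at most $U^2/R$ on that ball. We apply this to $\operatorname{Re}P$.
Let $\epsilon=1/(4U^2)$. Any $z\in V$ within distance $\epsilon R$ of $(1-\epsilon)z_0$ lies in $\mathcal B$ and is within distance $2\epsilon R$ of $z_0$.
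Hence it satisfies $\operatorname{Re}P(z)\ge1/2$.

Now take $t_g=R/K$ for $g\in S'$ and $t_g=R$ otherwise. Since $\abs{S'}\le2\abs{S}$, we have $\prod_gt_g\ge\abs{d_L}$.
Apply Lemma \ref{lem: cover} to the point of $L_\R$ which equals $(1-\epsilon)z_0$ on $S'$ and vanishes outside $S'$.
The projection of the resulting $\theta$ to $V$ is within distance $\sqrt nR/(2K)=\epsilon R$ of $(1-\epsilon)z_0$. Thus $P(\theta)\ne0$.
Moreover, the elements of $S'$ contribute at most $R^2$ to the sum in \eqref{eq: ball}, and the remaining ones
(which can exist only if $n\ge2$) contribute at most $nR^2/4$.
\end{proof}

\subsection{}
We can now carry out the determinant argument.

\begin{proof}[Proof of Proposition \ref{prop: finite}]
Denote the sum to be estimated by $\Sigma$. Put
\[
S=C\cup\{1\},\qquad r=\abs{S}=\delta n,\qquad B=\lceil x/n\rceil,\qquad T=(r+1)B.
\]
Let $\MM$ be the set of monomials
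\[
m=X_1^{a}\prod_{g\in S\setminus\{1\}}X_g^{b_g}\qquad\text{with}\qquad\lfloor a/n\rfloor+\sum_{g\in S\setminus\{1\}}b_g\le T.
\]
We write $a=a(m)$, $b_g=b_g(m)$, $b_1(m)=\lfloor a(m)/n\rfloor$ and $M=\abs{\MM}$, and we let $\bar a$ be the mean of $a(m)$ over $\MM$.

We first record some elementary estimates. As $m$ ranges over $\MM$, the vector $(b_g(m))_{g\in S}$ runs $n$ times through the
vectors of non-negative integers with sum at most $T$. The sum of $\binom{b_g}j$ over these vectors is $\binom{T+r}{r+j}$.
Hence, for each $g\in S$, the mean of $b_g$ is $T/(r+1)=B$, and the mean of $\binom{b_g}2$ is $T(T-1)/((r+1)(r+2))\le B^2$.
The mean of $(b_1+1)^2$ is thus at most $2B^2+3B+1\le6B^2$. Since $nb_1\le a<n(b_1+1)$, we get
\begin{equation} \label{eq: moments}
\bar a\ge nB\ge x,\qquad\sum_{m\in\MM}a(m)^2\le6M\bar a^2,\qquad\sum_{m\in\MM}\sum_{g\in S\setminus\{1\}}b_g(m)\le rBM\le\delta M\bar a.
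\end{equation}
Also $M=n\binom{T+r}r$ and $T+r\le3nB$, so that
\begin{equation} \label{eq: logM}
\log M\le\log n+T+r\le4\bar a.
\end{equation}

All monomials in $\MM$ have degree at most $U:=n(T+1)$, and $U\le2(n+1)x+n\le5x^2$.
Let $K$ and $R$ be as in Lemma \ref{lem: zero}. Then $K\le50x^{9/2}$ and
\begin{equation} \label{eq: logR}
0\le\log R\le\log\rd(L)+2\delta\log(50x^{9/2}).
\end{equation}
By that lemma, the vectors $(m(\theta))_{m\in\MM}$, where $\theta\in\OO_L$ satisfies \eqref{eq: ball}, are not contained in a hyperplane of $\C^\MM$.
We can therefore choose $\theta_1,\dots,\theta_M\in\OO_L$ satisfying \eqref{eq: ball} such that
\[
\Delta=\det\big(m(\theta_j)\big)_{m\in\MM,\ 1\le j\le M}
\]
is a non-zero element of $\OO_L$. We bound its norm from below and from above.

Let $p$ be a prime occurring in $\Sigma$, let $\PP$ be a prime of $L$ above $p$, and let $g\in C$ be the Frobenius element of $\PP$.
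Thus, $\theta^p\equiv g\theta\pmod\PP$ for all $\theta\in\OO_L$.
Write $m\in\MM$ as $X_1^aY$, where $Y$ does not involve $X_1$, put $u=\lfloor a/p\rfloor$, and set
\[
m^*=(X_1^p-X_g)^uX_1^{a-pu}Y.
\]
Then $m^*-m$ is an integral linear combination of the monomials $X_1^{a-pi}X_g^iY$, $1\le i\le u$.
All of them have smaller degree in $X_1$ than $m$, and all of them belong to $\MM$.
The latter is clear if $g=1$, and otherwise it follows from $\lfloor(a-pi)/n\rfloor\le\lfloor a/n\rfloor-i$, which holds since $p>n$.
The passage from the $m$ to the $m^*$ is therefore unitriangular, and $\Delta=\det(m^*(\theta_j))$.
In this determinant the row indexed by $m$ is divisible by $\PP^{\lfloor a(m)/p\rfloor}$.
As this holds for every $\PP$ above the unramified prime $p$, we see that $\Delta$ is divisible by $p^{e_p}$, where
\[
e_p=\sum_{m\in\MM}\lfloor a(m)/p\rfloor\ge M(\bar a/p-1).
\]
Using Chebyshev's bound $\sum_{p\le x}\log p\le2x\le2\bar a$, we obtain
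\begin{equation} \label{eq: lower}
\frac1n\log\abs{\Nm_{L/\Q}\Delta}\ge M\bar a(\Sigma-2).
\end{equation}

For the upper bound, let $h\in\Gamma$. The entries of the determinant $h\Delta$ are
\[
(h\theta_j)^{a(m)}\prod_{g\in S\setminus\{1\}}(hg\theta_j)^{b_g(m)}.
\]
By \eqref{eq: ball} we have $\abs{hg\theta_j}\le\sqrt nR$. For the first factor we use instead the inequality
$a\log y\le2a\sqrt y\le\bar ay+a^2/\bar a$, valid for $y>0$ and $a\ge0$. It gives
\[
\abs{h\theta_j}^a\le R^a\exp\big(\bar a\abs{h\theta_j}/R+a^2/\bar a\big).
\]
Expanding $h\Delta$ into its $M!$ terms and using \eqref{eq: moments}, we find that
\[
\log\abs{h\Delta}\le M\log M+M\bar a\log R+\frac{\bar a}R\sum_{j=1}^M\abs{h\theta_j}+6M\bar a+\delta M\bar a\log(\sqrt nR).
\]
By \eqref{eq: ball} and the Cauchy--Schwarz inequality, the mean of $\abs{h\theta_j}$ over $h\in\Gamma$ is at most $R$.
Averaging over $h$ and using \eqref{eq: logM}, we get
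\begin{equation} \label{eq: upper}
\frac1n\log\abs{\Nm_{L/\Q}\Delta}\le M\bar a\Big((1+\delta)\log R+\frac\delta2\log n+11\Big).
\end{equation}
Finally, we combine \eqref{eq: logR}, \eqref{eq: lower} and \eqref{eq: upper}. Since $\delta\le1$ and $n\le x$, they yield
\[
\Sigma\le(1+\delta)\log\rd(L)+\frac{37}2\,\delta\log x+4\log50+13,
\]
and the proposition follows.
\end{proof}

\section{$\ell$-adic representations} \label{sec: ladic}

\subsection{}
Fix a prime $\ell$ and a continuous representation
\[
\rho:\Gal(\overline\Q/\Q)\rightarrow\GL(N,\Z_\ell)
\]
which is unramified outside a finite set of primes.
(Representations over a finite extension of $\Q_\ell$ are included, by restricting scalars and choosing a stable lattice.)
The image $G$ of $\rho$ is a compact $\ell$-adic Lie group. We assume that its dimension $d$ is positive, and denote its Haar probability measure by $\mu$.
From now on, $\sigma_p\subset G$ is the Frobenius class of $p$.
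Implied constants may depend on $\rho$, and on the function $f$ introduced below.

For $k\ge1$ let $G_k$ be the kernel of reduction modulo $\ell^k$ on $G$, and let $L_k$ be the Galois extension of $\Q$ with group $G/G_k$.
Since $G$ is a compact analytic submanifold of dimension $d$ of the space of matrices, the degree $n_k$ of $L_k$ satisfies
\begin{equation} \label{eq: nk}
\ell^{dk}\ll n_k\ll\ell^{dk}
\end{equation}
(see \cite[\S3]{Se81}). For any subset $C\subset G$ we put $\mu_k(C)=\mu(CG_k)$. If $C$ is stable under conjugation, we also put
\[
\Sigma(x;C)=\sum_{p\le x,\ \sigma_p\subset C}\frac{\log p}p.
\]
By Mertens's theorem we always have $\Sigma(x;C)\le\log x+O(1)$. If $C$ is open and closed, then by the Chebotarev density theorem
\begin{equation} \label{eq: cheb}
\Sigma(x;C)=(\mu(C)+o(1))\log x.
\end{equation}
The \emph{lower logarithmic density} of a set of primes $\mathcal P$ will mean the lower limit of
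$(\log x)^{-1}\sum_{p\le x,\,p\in\mathcal P}\log p/p$ as $x\rightarrow\infty$.

The following lemma is a weak form of a theorem of Sen \cite{Sen}. We give a direct proof.

\begin{lemma} \label{lem: rd}
We have $\log\rd(L_k)\le k\log\ell+O(\log(k+1))$ for $k\ge1$.
\end{lemma}

\begin{proof}
Let $1\le j\le k\le2j$. Then $G_j/G_k$ is abelian and killed by $\ell^{k-j}$.
Let $F'/F$ be a completion of $L_k/L_j$ at a place above $\ell$, and let $e$ be the absolute ramification index of $F$.
By means of the logarithm one sees that every element of the $i$-th unit group of $F$ is an $\ell^{k-j}$-th power once $i>e(k-j+1)$.
By local class field theory, every character of $\Gal(F'/F)$ therefore has conductor exponent at most $e(k-j+2)$.
The conductor-discriminant formula shows that the different of $F'/F$ divides $\ell^{k-j+2}$.

Applying this along the sequence $k,\lceil k/2\rceil,\dots,1$, we see that the part above $\ell$ of the different of $L_k/L_1$ divides
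$\ell^{k+2\lceil\log_2k\rceil}$. Since $L_k/L_1$ is an $\ell$-extension, it is tamely ramified above every prime $q\ne\ell$,
and the part of its different above $q$ divides $q$. Only the finitely many primes at which $\rho$ is ramified contribute.
The lemma follows from the transitivity of the different.
\end{proof}

\begin{proposition} \label{prop: tower}
For all $k\ge1$, all $x\ge1$ and all conjugation-stable sets $C\subset G$ we have
\begin{equation} \label{eq: tower}
\Sigma(x;C)\le\Sigma(n_k;C)+k\log\ell+O\big(\mu_k(C)(k+\log x)+\log(k+1)\big),
\end{equation}
and in particular
\begin{equation} \label{eq: tower2}
\Sigma(x;C)\le(d+1)k\log\ell+O\big(\mu_k(C)(k+\log x)+\log(k+1)\big).
\end{equation}
The implied constants depend only on $\rho$.
\end{proposition}

\begin{proof}
For \eqref{eq: tower} we may assume that $C\ne\emptyset$ and $x\ge n_k$. Apply Proposition \ref{prop: finite} to $L_k$ and the image of $C$ in $G/G_k$,
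for which $\delta\le\min(1,2\mu_k(C))$, and use Lemma \ref{lem: rd}.
The second inequality follows from the first, Mertens's theorem and \eqref{eq: nk}.
\end{proof}

\subsection{}
We first consider a fixed small subset of $G$.

\begin{definition}
Let $\kappa>0$. We say that $C\subset G$ has codimension at least $\kappa$ if $\mu_k(C)\ll_C\ell^{-\kappa k}$ for $k\ge1$.
\end{definition}

In Serre's terminology, this means that the M-dimension of $C$ is at most $d-\kappa$.
By \cite[Th\'eor\`eme 8]{Se81}, a closed analytic subset of $G$ of dimension at most $d-\kappa$ has this property.

\begin{theorem} \label{thm: thin}
Let $C\subset G$ be a conjugation-stable set of codimension at least $\kappa$. Then as $x\rightarrow\infty$,
\[
\Sigma(x;C)\le\frac1\kappa\log\log x+O_C(\log\log\log x).
\]
\end{theorem}

\begin{proof}
Let $k$ be the least positive integer with $\ell^{\kappa k}\ge\log x$. Then $\mu_k(C)\ll_C1/\log x$, and \eqref{eq: tower} gives
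\[
\Sigma(x;C)\le\Sigma(n_k;C)+\frac1\kappa\log\log x+O_C(\log\log\log x).
\]
By \eqref{eq: nk} we have $\log n_k\ll_C\log\log x$. Estimating $\Sigma(n_k;C)$ by Mertens's theorem, we first obtain $\Sigma(x;C)\ll_C\log\log x$.
Applying this bound with $n_k$ in place of $x$, we get $\Sigma(n_k;C)\ll_C\log\log\log x$, which completes the proof.
\end{proof}

\begin{remark}
Let $\pi_C(x)$ be the number of primes $p\le x$ with $\sigma_p\subset C$. By partial summation, Theorem \ref{thm: thin} is an averaged form of the
inequality $\pi_C(x)\le(\kappa^{-1}+o(1))x/(\log x)^2$, and it implies this inequality along a sequence $x\rightarrow\infty$.
We are not able to prove it for all large $x$.
\end{remark}

\subsection{}
Let $E$ be a finite extension of $\Q_\ell$ and let $f:G\rightarrow E$ be a locally analytic class function, for example the trace.
We write $a_p=f(\sigma_p)$. Let $G^f$ be the set of points of $G$ at which the germ of $f$ is not constant.
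A power series which is constant on a non-empty open subset of a ball of convergence is constant on the whole ball.
Hence $G^f$ is open and closed. It is also stable under conjugation. Put
\[
\beta=\mu(G^f).
\]
If $\beta=0$, then $f$ is locally constant and takes only finitely many values.

We can now state the main result.

\begin{theorem} \label{thm: main}
For a finite non-empty set $A\subset E$ let $C_A=G^f\cap f^{-1}(A)$.
\begin{enumerate}
\item \label{part: single} For each $t\in E$ we have $\Sigma(x;C_{\{t\}})\le\log\log x+O_t(\log\log\log x)$ as $x\rightarrow\infty$.
\item \label{part: unif} Uniformly in $A$ and $x\ge3$ we have $\Sigma(x;C_A)\ll\log\abs{A}+\log\log x$.
\item \label{part: const} Uniformly in $A$ we have $\Sigma(x;C_A)\le(d+1)\log\abs{A}+o(\log x)$ as $x\rightarrow\infty$.
\end{enumerate}
\end{theorem}

We need a standard estimate for the fibers of $f$.

\begin{lemma} \label{lem: fibers}
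There exists $\alpha>0$ such that $\mu_k(C_{\{t\}})\ll\ell^{-\alpha k}$ for all $t\in E$ and $k\ge1$.
If $W\subset G$ is an open and closed set on which the differential of $f$ does not vanish, then
$\mu_k(W\cap f^{-1}(t))\ll_W\ell^{-k}$ for all $t\in E$ and $k\ge1$.
\end{lemma}

\begin{proof}
The function $f$ is Lipschitz, and for large $k$ the sets $G^f$ and $W$ are unions of cosets of $G_k$.
It is therefore enough to show, uniformly in $t$ and $0<\epsilon\le1$, that the set where $\abs{f-t}_\ell\le\epsilon$
meets $G^f$ in measure $\ll\epsilon^\alpha$ and meets $W$ in measure $\ll_W\epsilon$.
Note that in an analytic chart, $\mu$ is locally a constant multiple of the Haar measure of $\Q_\ell^d$.

Near any point of $W$ there is a $\Q_\ell$-linear form $\lambda$ on $E$ such that $\lambda\circ f$ is part of a system of coordinates.
The assertion for $W$ follows by compactness.

For $G^f$, the square of the measure in question is at most the measure of the set of $(g,h)\in G^f\times G^f$ with $\abs{f(g)-f(h)}_\ell\le\epsilon$.
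The function $f(g)-f(h)$ has a non-zero germ at every point of $G^f\times G^f$.
By the Weierstrass preparation theorem, near each of its zeros and in suitable coordinates it is the product of a unit and a monic
polynomial, of degree $m\ge1$ say, in the first coordinate.
Such a polynomial has absolute value at most $\epsilon$ only within distance $\epsilon^{1/m}$ of one of its roots.
By Fubini's theorem, the neighborhood contributes $\ll\epsilon^{1/m}$, and we conclude again by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The set $C_{\{t\}}$ is a closed analytic subset of $G$ of dimension at most $d-1$. Hence part \ref{part: single} follows from Theorem \ref{thm: thin}.

For part \ref{part: unif}, let $k$ be the least positive integer with $\ell^{\alpha k}\ge\abs{A}\log x$.
Then $\mu_k(C_A)\ll1/\log x$ by Lemma \ref{lem: fibers}, and \eqref{eq: tower2} gives $\Sigma(x;C_A)\ll k$, as required.

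For part \ref{part: const} we may assume that $\abs{A}\le x$, by Mertens's theorem. Let $\epsilon>0$.
The set $Z$ of points of $G^f$ at which the differential of $f$ vanishes is closed and stable under conjugation.
It has measure zero, being locally contained in the zero set of a non-zero power series.
Fix $j$ with $\mu(ZG_j)\le\epsilon$ and put $W=G^f\setminus ZG_j$. By \eqref{eq: cheb} we have $\Sigma(x;ZG_j)\le2\epsilon\log x$ for large $x$.
Let $k$ be the least positive integer with $\ell^k\ge\abs{A}\log x$. Then $k\ll\log x$, and $\mu_k(W\cap C_A)\ll_\epsilon1/\log x$ by Lemma \ref{lem: fibers}.
Thus \eqref{eq: tower2} gives
\[
\Sigma(x;W\cap C_A)\le(d+1)\log\abs{A}+O_\epsilon(\log\log x).
\]
Altogether, $\Sigma(x;C_A)\le(d+1)\log\abs{A}+3\epsilon\log x$ once $x$ exceeds a bound which is independent of $A$.
\end{proof}

\begin{corollary} \label{cor: values}
Suppose that $\beta>0$.
\begin{enumerate}
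\item \label{part: many} We have $\#\{a_p:p\le x\}\ge x^{\beta/(d+1)-o(1)}$ as $x\rightarrow\infty$.
\item \label{part: size} Suppose that $a_p\in\Z$ for all large $p$. Then for any $\eta>0$, the primes with $\abs{a_p}>p^\eta$
have lower logarithmic density at least $\beta-(d+1)\eta$.
\item \label{part: factor} Suppose in addition that $\abs{a_p}\le p^w$ for some $w>0$ and all large $p$. Then the primes for which $a_p$ is non-zero and has a
prime factor larger than $\log p$ have lower logarithmic density at least $\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq: cheb} we have $\Sigma(x;G^f)=(\beta+o(1))\log x$. We compare this with part \ref{part: const} of Theorem \ref{thm: main}.
For the first assertion take $A=\{a_p:p\le x\}$, so that $\Sigma(x;C_A)=\Sigma(x;G^f)$.
For the second take $A=\Z\cap[-x^\eta,x^\eta]$.
For the third let $A$ consist of $0$ and the integers in $[-x^w,x^w]$ with no prime factor larger than $\log x$. For any fixed $\epsilon>0$, Rankin's bound gives
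\[
\abs{A}\le1+2x^{w\epsilon}\prod_{q\le\log x}(1-q^{-\epsilon})^{-1}\le x^{w\epsilon+o(1)},
\]
since the product over the primes $q$ has $o(\log x)$ bounded factors. Thus $\log\abs{A}=o(\log x)$.
\end{proof}

\begin{remark}
The choice $A=\{a_p:p\le x\}$ also shows that for $\beta>0$ the order of magnitude $\log\abs{A}$ in Theorem \ref{thm: main} cannot be improved.
\end{remark}

\begin{remark}
Apart from the values of the constants, the base field is immaterial.
Let $\rho$ be a finitely ramified representation of the absolute Galois group of a number field $F$, with infinite image $G$,
and let $G'$ be the image of the representation induced from $\rho\oplus1$ to $\Gal(\overline\Q/\Q)$.
The image $H\subset G'$ of the Galois group of $F$ has index $[F:\Q]$ and contains $G'_k$, and the natural surjection $H\rightarrow G$ maps $G'_k$ into $G_k$.
For a conjugation-stable $C\subset G$, let $C'$ be the union of the (at most $[F:\Q]$) conjugates in $G'$ of its preimage in $H$.
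Then $\mu_k(C')\le\mu_k(C)$. With finitely many exceptions, a prime $\pp$ of $F$ of degree one with $\sigma_\pp\subset C$ lies above a prime $p$ with $\sigma_p\subset C'$.
The primes of higher degree contribute $O(1)$, so \eqref{eq: tower2} gives
\[
\sum_{\Nm\pp\le x,\ \sigma_\pp\subset C}\frac{\log\Nm\pp}{\Nm\pp}\ll k+\mu_k(C)\log x.
\]
Hence part \ref{part: unif} of Theorem \ref{thm: main} holds over $F$, with the same proof. In particular, if $\beta>0$, then for some $c>0$ and all large $x$
there are at least $x^c$ distinct values $a_\pp$ with $\Nm\pp\le x$.
\end{remark}

\section{Point counts of schemes} \label{sec: schemes}

For a separated scheme $X$ of finite type over $\Z$ write $N_X(p)=\abs{X(\F_p)}$.
The general Sato--Tate conjecture (see \cite[Chapter 8]{Se12}) predicts that a difference of two such functions cannot be unbounded and yet grow
more slowly than every power of $p$. We can now prove this.

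\begin{theorem} \label{thm: schemes}
Let $X$ and $Y$ be separated schemes of finite type over $\Z$, and suppose that $a_p=N_X(p)-N_Y(p)$ is unbounded.
Then there exists $c>0$ such that
\[
\#\{a_p:p\le x\}\ge x^c
\]
for all large $x$, and such that the primes with $\abs{a_p}>p^c$ have positive lower logarithmic density.
\end{theorem}

\begin{proof}
By the theorems of Grothendieck and Deligne recalled in \cite[Chapter 4]{Se12}, for all but finitely many $p$ the Galois modules
$H^i_c(X_{\overline\Q},\Q_\ell)$ are unramified at $p$, and $N_X(p)$ is the alternating sum of the traces of the geometric Frobenius on them.
The same holds for $Y$. Let $\rho$ be the direct sum of all these modules and let $G$ be its image.
Then $a_p=f(\sigma_p)$ for all large $p$, where $f$ is a virtual character of $G$.
As the $a_p$ are unbounded, $f$ is not locally constant. Thus $d\ge1$ and $\beta>0$, and by Corollary \ref{cor: values} any positive $c<\beta/(d+1)$ will do.
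\end{proof}

\section{Abelian varieties} \label{sec: av}

Let $J$ be an abelian variety of dimension $g\ge1$ over $\Q$, and let $a_p\in\Z$ be the trace of Frobenius on its $\ell$-adic Tate module
at a prime $p\ne\ell$ of good reduction. The image $G$ of the Galois group is contained in $\GSp(2g,\Q_\ell)$, so that $d\le2g^2+g+1$.

\begin{theorem} \label{thm: av}
For every integer $t\ne0$ we have
\[
\sum_{p\le x,\ a_p=t}\frac{\log p}p\le\log\log x+O_{J,t}(\log\log\log x).
\]
If the Zariski closure of $G$ is connected, then this also holds for $t=0$, and moreover:
\begin{enumerate}
\item $\#\{a_p:p\le x\}\ge x^{1/(2g^2+g+2)-o(1)}$.
\item For any $\eta>0$, the primes with $\abs{a_p}>p^\eta$ have lower logarithmic density at least $1-(2g^2+g+2)\eta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be the trace. By Bogomolov's theorem \cite{Bo}, $G$ contains an open subgroup of the group of homotheties $\Z_\ell^\times$.
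Since $f(\lambda\gamma)=\lambda f(\gamma)$ for a homothety $\lambda$, every $\gamma\in G$ with $f(\gamma)\ne0$ lies in $G^f$.
The first assertion therefore follows from part \ref{part: single} of Theorem \ref{thm: main}.

If the Zariski closure of $G$ is connected, then every non-empty open subset of $G$ is Zariski dense in it, because it contains a coset of a subgroup of finite index.
The trace vanishes on the open set $G\setminus G^f$ but not at the identity. Hence $G^f=G$ and $\beta=1$.
The remaining assertions follow from Theorem \ref{thm: main} and Corollary \ref{cor: values}.
\end{proof}

The connectedness assumption is satisfied in the generic case considered in \cite{CDSS,CW}, where $G$ is open in $\GSp(2g,\Q_\ell)$.

\section{Modular forms} \label{sec: mf}

Finally, let $\sum_{n\ge1}a_nq^n$ be a normalized newform of weight at least $2$, without complex multiplication and with coefficients in $\Z$.
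An example is $a_n=\tau(n)$, the Ramanujan function.

\begin{theorem} \label{thm: mf}
The coefficients $a_p$ have the following properties.
\begin{enumerate}
\item $\#\{a_p:p\le x\}\ge x^{1/5-o(1)}$.
\item For every $t\in\Z$ we have $\sum_{p\le x,\,a_p=t}\log p/p\le(1+o(1))\log\log x$.
\item For a set of primes $p$ of logarithmic density one, $a_p$ is non-zero and has a prime factor larger than $\log p$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Deligne, the $a_p$ are, for all but finitely many $p$, the traces of Frobenius in a finitely ramified representation with values in $\GL(2,\Z_\ell)$.
Its image is open, since the form has no complex multiplication (see \cite{Ri}).
Thus $d=4$ and $\beta=1$. As the $a_p$ are polynomially bounded, Theorem \ref{thm: main} and Corollary \ref{cor: values} apply.
\end{proof}

\begin{remark}
The third part may be compared with the result of Bilu, Gun and Naik \cite{BGN}, who obtain a prime factor larger than
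$(\log p)^{1/8}(\log\log p)^{3/8-\epsilon}$, but for a set of primes of natural density one.
To replace logarithmic by natural density in our results one would need a version of Proposition \ref{prop: finite} for the primes in an interval $[x,2x]$.
The determinant argument in its present form does not provide this.
\end{remark}

\end{document}
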